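\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\K{\mathbb{K}}
\newcommand\D{\mathcal{D}}
\newcommand\mf{\mathfrak{m}}
\newcommand\af{\mathfrak{a}}
\newcommand\s{\mathfrak{s}}
\newcommand\kh{\widetilde{\mathit{Kh}}}
\newcommand\ckh{\widetilde{\mathit{CKh}}}
\newcommand\sz{\widetilde{\mathit{Sz}}}
\newcommand\hmt{\widetilde{\mathit{HM}}}
\newcommand\hmto{\check{\mathit{HM}}}
\newcommand\hmfrom{\widehat{\mathit{HM}}}
\newcommand\hmred{\mathit{HM}_{\mathrm{red}}}
\newcommand\hf{\widehat{\mathit{HF}}}
\newcommand\dtw{d^{\mathrm{tw}}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Szab\'o's differential and monopole Floer homology]{Szab\'o's differential and the link surgery spectral sequence in monopole Floer homology}
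\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bloom's spectral sequence runs from the reduced Khovanov homology of a link to the monopole Floer homology of its branched double cover. We show that the underlying complex is filtered by the $\delta$-grading, and that the associated graded complex is Szab\'o's combinatorial one. This yields a spectral sequence from Szab\'o homology to Floer homology, and proves one inequality in Szab\'o's conjecture that the two are isomorphic. Equality holds for links of Khovanov width at most three.

We then show that equality fails for infinitely many torus knots, among them the left-handed $(7,15)$ torus knot. This disproves the conjectures of Szab\'o and Seed. It also shows that the differentials in Bloom's spectral sequence need not be homogeneous for the quantum grading.
\end{abstract}

\maketitle
\tableofcontents

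\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OS} found a spectral sequence from the reduced Khovanov homology $\kh(L)$ of a link to the Heegaard Floer homology $\hf(-\Sigma(L))$ of its branched double cover. Bloom \cite{Bl} constructed its gauge-theoretic counterpart, which converges to the monopole Floer group $\hmt(-\Sigma(L))$. The two limits are isomorphic by \cite{KLT}. There are now versions with integer coefficients, due to Scaduto \cite{Sca} for instantons and to Qiu and Ye \cite{QY} for monopoles. In each case the higher differentials are defined by counting solutions of differential equations.

Szab\'o \cite{Sz} proposed a combinatorial model. He added explicit higher terms to the Khovanov differential and conjectured that the resulting homology is that of the branched double cover. Seed \cite[Conjectures 1.1 and 1.2]{Seed} stated the conjecture for knots, both for the pages and for the rank of the limit. He and Zhan confirmed the rank for all but eleven knots of at most 14 crossings. Saltz \cite{Sa1} later reported a discrepancy between Szab\'o's maps and certain polygon counts, but retained the conjecture on homology. To our knowledge, neither inequality between the two ranks was known.

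Szab\'o's differential lowers the grading $\delta=q/2-t$ by exactly one, where $t$ and $q$ are the homological and quantum gradings. Baldwin \cite[Conjecture 1.1]{Bal} conjectured the same for the differentials of Ozsv\'ath and Szab\'o. Bloom proved it modulo 2 for his differentials, and expected the full bigrading to pass to the higher pages \cite[\S1.2]{Bl}.

This paper has two aims. The first is to prove that Szab\'o's differential is the leading term of Bloom's. The second is to show that the remaining terms can change the homology.

\subsection{Statement of results}
We work over $\F=\Z/2$. Let $\ckh(\D)$ be the reduced Khovanov chain group of a based diagram $\D$ of $L$. Write $d_{\mathrm{Sz}}$ for Szab\'o's differential on it and $\sz(L)$ for the homology. Theorems 1.3 and 1.5 of \cite{Bl} give a filtered complex with $E^2=\kh(L)$ and homology $\hmt(-\Sigma(L))$, together with a mod 2 grading. We refine them as follows.

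\begin{theorem}\label{thm:main}
For every connected diagram $\D$, Bloom's complex is filtered homotopy equivalent to
\[
\bigl(\ckh(\D),\ d_{\mathrm{Sz}}+D_{3}+D_{5}+\cdots\bigr),
\]
filtered by $t$, where $D_i$ lowers $\delta$ by $i$ and raises $t$ by at least two. In particular, there is a spectral sequence from $\sz(L)$ to $\hmt(-\Sigma(L))$, and
\[
\dim\kh(L)\ \ge\ \dim\sz(L)\ \ge\ \dim\hmt(-\Sigma(L))=\dim\hf(-\Sigma(L)).
\]
\end{theorem}

\begin{corollary}\label{cor:width}
Suppose that the differentials $d^2,\dots,d^k$ of Bloom's spectral sequence lower $\delta$ by exactly one, each page being graded as the homology of the previous one. Then the pages through $E^{k+1}$ agree with Szab\'o's as bigraded vector spaces. This holds for all $k$ if $\kh(L)$ lies in three consecutive $\delta$-gradings. If $\sz(L)$ lies in three consecutive $\delta$-gradings, then $\dim\sz(L)=\dim\hmt(-\Sigma(L))$.
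\end{corollary}

Some hypothesis is needed here, even for knots. Let $K_p$ be the left-handed $(p,2p+1)$ torus knot.

\begin{theorem}\label{thm:torus}
For every odd $p\ge7$,
\[
\dim\sz(K_p)\ \ge\ 2p-1,\qquad \dim\hmt(-\Sigma(K_p))=\dim\hf(-\Sigma(K_p))=2p-3 .
\]
Moreover, the ratio $\dim\sz(K)/\dim\hf(-\Sigma(K))$ is unbounded as $K$ ranges over all knots.
\end{theorem}

Both of Seed's conjectures therefore fail. Unreduced Szab\'o homology is two copies of the reduced theory \cite{Sa2}, so Szab\'o's original conjecture fails too. Together with Corollary \ref{cor:width}, the theorem also answers the grading question for monopoles.

\begin{corollary}
For odd $p\ge7$, some differential $d^k$ in Bloom's spectral sequence for $K_p$ is not homogeneous of bidegree $(k,2k-2)$ in $(t,q)$.
\end{corollary}

\subsection{Philosophy and future directions}
We count no new monopoles. With suitable local coefficients, the complex at each vertex of the cube becomes a Koszul resolution, and the ambiguity in the map along a face is an $\Ext$ group. In the leading $\delta$-degree these groups vanish, except for edges and for one kind of square. The surgery exact triangle handles that square, so the leading term is forced.

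The same argument filters the complex over $\F[[U]]$. If the spectral sequence of Theorem \ref{thm:main} collapsed for $K_p$, then the part nearest the extreme $\delta$-grading would behave as it does for $K_3$, where the torsion is killed by $U$. For $p\ge7$ the corresponding torsion class is not killed by $U$, and this gives the contradiction.

The use of local coefficients to make disconnected resolutions acyclic is due to Baldwin, Ozsv\'ath and Szab\'o; see \cite{KK,BL}. Roberts \cite{Rob} and Jaeger \cite{J} developed it for Khovanov homology. Kronheimer and Mrowka \cite{KM2} constructed a quantum filtration for singular instantons by other means. Daemi's abelian theory \cite{Dae} and the anti-diagonal filtration \cite{SS,Tw} guided the search for an example, although the proofs do not use them.

Three questions remain untouched. We do not prove the analogue of Theorem \ref{thm:main} for the Heegaard Floer complex, so Baldwin's conjecture is refuted here only in its monopole form. We do not prove that the intermediate pages of the new spectral sequence are link invariants. Finally, we do not know the smallest counterexample.

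\section{Szab\'o's complex with twisted coefficients}\label{sec:sz}

This section and the next are purely algebraic. Fix a connected diagram $\D\subset S^2$ with $n\geq 1$ crossings, of which $n_+$ are positive, and fix a checkerboard coloring and a basepoint $z_0$. Choose a finite set $P$ of further points, called \emph{marks}, with at least one on each edge. Put
\[
R=\F[\Z^P]=\F[T_z^{\pm1}:z\in P],\qquad x_z=1+T_z,\qquad \mf=(x_z:z\in P),
\]
and let $\K$ be the fraction field of $R$.

A vertex $I\in\{0,1\}^n$ has a weight $w(I)$, the sum of its coordinates. Its resolution has one based circle and $b_I$ unbased circles. Give each circle $c$ a variable $X_c$ with $X_c^2=0$. Let $V_I$ be spanned by the monomials divisible by the variable of the based circle, so that $\ckh(\D)=\bigoplus V_I$. If a monomial omits $h$ of the variables, its grading is
\begin{equation}\label{eq:delta}
\delta=h-\tfrac12\bigl(b_I+w(I)\bigr)+\tfrac12n_+ .
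\end{equation}

For an unbased circle $c$, set $T_c=\prod_{z\in c}T_z$. The exponent vectors of these monomials form a basis of a direct summand $A_I\subset\Z^P$. Let $\af_I\subset R$ be generated by the elements $1+T_c$, and put $R_I=R/\af_I=\F[\Z^P/A_I]$. Then
\[
K_I=\Bigl(V_I\otimes R,\ \ \partial=\sum_{c\ \mathrm{unbased}}(1+T_c)X_c\Bigr)
\]
is the Koszul resolution of $R_I$, with homological degree $h$.

\subsection{The differential}
Orient the surgery arc at each crossing. A face $I<J$ then gives a \emph{configuration} $\mathcal C$ of starting circles and oriented arcs, and surgery on the arcs gives the ending circles. Szab\'o assigns to it a map $F_{\mathcal C}$, and $d_{\mathrm{Sz}}$ is the sum of these maps. Call a starting circle a \emph{leaf} if it contains exactly one endpoint of an arc. We use the following facts from \cite[\S\S2--6]{Sz}.

\begin{enumerate}
\item[(S1)] For one arc, $F_{\mathcal C}$ is Khovanov's map. In general it is the identity on circles meeting no arc, and it vanishes if the rest of $\mathcal C$ is disconnected. It is natural under orientation-preserving diffeomorphisms of $S^2$, preserves the reduced subspace, and lowers $\delta$ by one.
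\item[(S2)] If $\mathcal C$ has a leaf and at least two arcs, then $F_{\mathcal C}=0$ unless $\mathcal C$ has \emph{type E}, which is a condition on each pair of arcs. In type E, a central starting circle meets every arc, the other starting circles meeting arcs are leaves, and a central ending circle meets every dual arc. The map sends the product of the leaf variables to the variable of the central ending circle, and kills the other monomials in the circles meeting arcs.
\item[(S3)] Two leaves attached on the same side of a circle have type E exactly when both arcs point toward that circle or both point away. Two arcs with interleaved endpoints on one circle do not have type E.
\item[(S4)] For every configuration, the sum of the composites over all ordered partitions of the arcs into two nonempty sets is zero. Reversing an arc conjugates the total differential by $1+H$, where $H$ is supported on the edges belonging to that arc.
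\end{enumerate}

Given $I\le J$ and $S\subset P$, enlarge the configuration of the face as follows. For each $z\in S$, put a small circle $c_z$ in the black region beside $z$, with an arc pointing from $c_z$ to $z$. The ending circles are unchanged. Define $D_{IJ,S}:V_I\to V_J$ by multiplying by $\prod_{z\in S}X_{c_z}$ and applying Szab\'o's map, with $D_{II,\emptyset}=0$. Set
\[
\dtw=\sum_{I\le J}\ \sum_{S\subset P}x^S D_{IJ,S},\qquad x^S=\prod_{z\in S}x_z .
\]

\begin{lemma}\label{lem:tw}
The map $\dtw$ is a differential on $\bigoplus K_I$. It lowers $\delta$ by one and equals $d_{\mathrm{Sz}}$ modulo $\mf$. Its component at a vertex is $\partial$. Its component along an edge $I<J$ has entries in $\F[A_I+A_J]$.
\end{lemma}

\begin{proof}
The statements about $\delta$ and $\mf$ follow from the definition and (S1). For disjoint $S,S'\subset P$, the coefficient of $x^S(x^{S'})^2$ in $(\dtw)^2$, from $I$ to $J$, is
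\begin{equation}\label{eq:square}
\sum_{I\le I'\le J}\ \sum_{S=S_1\sqcup S_2}D_{I'J,\,S_2\cup S'}\,D_{II',\,S_1\cup S'} .
\end{equation}
Add a small circle at each mark of $S\cup S'$. For $z\in S'$, add a second small circle $c_z'$ outside $c_z$, with an arc pointing from $c_z'$ to $c_z$. Apply (S4) to an input divisible by the variables of all the small circles, and consider the two arcs at a mark $z\in S'$.

Suppose they lie in the same factor. Since $c_z'$ is a leaf, that factor can be nonzero only if it has type E with central circle $c_z$. This is excluded by (S3). Suppose next that only the outer arc lies in the first factor. That factor is then either disconnected or the merge of $X_{c_z}X_{c'_z}$, so it vanishes. In the remaining terms, the inner arc lies in the first factor and the outer arc in the second, for every $z\in S'$. These terms sum to \eqref{eq:square}, which therefore vanishes.

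At a vertex, a nonempty set $S$ contributes only if it lies on one circle $c$, and then it acts by $X_c$, by (S1)--(S3). Since $\sum_{\emptyset\ne S\subset c}x^S=1+T_c$, we obtain $\partial$.

Along an edge, (S2) shows that a nonempty $S$ contributes only if it lies on one unbased circle $c$ of the resolution with more circles. Whether it contributes depends on $c$, the coloring and the oriented arc, but not on $S$. Hence every entry is $0$, $1$ or some such $T_c$.
\end{proof}

We will need the edge maps a little more precisely. A split sends $X_c$ to $X_{c_1}X_{c_2}$. A merge sends $X_{c_1}$ to $\beta_1X_c$ and $X_{c_2}$ to $\beta_2X_c$, where $\beta_1\in\{1,T_{c_2}\}$ and $\beta_2\in\{1,T_{c_1}\}$. For unbased circles, commutation with $\partial$ says that
\[
1+T_{c_1}T_{c_2}=\beta_1(1+T_{c_1})+\beta_2(1+T_{c_2}).
\]
Thus
\begin{equation}\label{eq:merge}
(\beta_1,\beta_2)=(T_{c_2},1)\quad\text{or}\quad(1,T_{c_1}).
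\end{equation}
The alternative depends only on the coloring and the oriented arc. The same rule therefore gives the one relevant coefficient when a circle is based.

\subsection{Ladybugs}
Following \cite{LS}, call a square $I<J$ a \emph{ladybug} if its two arcs have interleaved endpoints on one circle. Then $R_I=R_J$. The endpoints cut the circle into four segments, which we number cyclically. Restoring the two crossings turns the circle into a two-component unlink. One component consists of segments 1 and 3, the other of segments 2 and 4, and one passes over the other at both crossings.

Regard $z_0$ as an extra mark with $T_{z_0}=\prod_{z\in P}T_z^{-1}$. Let $\alpha_i\in R_I$ be the product of the $T_z$ on segment $i$. Then $\alpha_1\alpha_2\alpha_3\alpha_4=1$, and any three of the $\alpha_i$ belong to a basis of the group of monomials of $R_I$. Put
\[
u=\alpha_1\alpha_2,\qquad v=\alpha_2\alpha_3 .
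\]
The new circles at the two intermediate vertices have monomials $u^{\pm1}$ and $v^{\pm1}$.

Consider any differential on the square which equals $\partial$ at the vertices and lowers $\delta$. After inverting $1+u$ and $1+v$, the intermediate Koszul complexes are acyclic. The cube spectral sequence then has a single differential, which is multiplication by an element
\[
\Phi\in R_I\bigl[(1+u)^{-1},(1+v)^{-1}\bigr].
\]
It goes from $h=0$ to $h=0$, so it depends only on the terms lowering $\delta$ by one.

\begin{lemma}\label{lem:lady}
One of the two sides of the projection sphere, which we call the \emph{lower} side, has the following property. For every ladybug, if segments $1$ and $3$ form the lower component, then the element $\Phi$ of $\dtw$ is
\[
\Phi_{\mathrm{Sz}}=\frac{u+v}{(1+u)(1+v)} .
\]
\end{lemma}

\begin{proof}
Start with the product of all the variables, split, apply the contraction of the intermediate Koszul complex, and merge. This gives $\beta_1/(1+T_{c_2})$ or $\beta_2/(1+T_{c_1})$, according to the contraction used. By \eqref{eq:merge} and $T_{c_1}T_{c_2}=1$, both expressions equal $1/(1+T_{c_i})$, where $i$ is determined by the coloring and the oriented arc. The diagonal of the square contributes $0$ or $1$, because (S2) and (S3) exclude nonempty sets $S$. Since $1/(1+u^{-1})=1+1/(1+u)$, we obtain
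\[
\Phi=\frac1{1+u}+\frac1{1+v}+\epsilon,\qquad\epsilon\in\F .
\]
The numerator is $u+v$ or $1+uv$. Up to a monomial, these are $\alpha_1+\alpha_3$ and $\alpha_2+\alpha_4$. So $\Phi$ singles out one of the two components.

The calculation shows that this choice does not depend on the marks, the basepoint or the other circles. Nor does it depend on the orientations of the arcs, since by (S4) a reversal conjugates $\dtw$ by a map which is the identity at each vertex. Finally, any two colored ladybugs are related by an orientation-preserving diffeomorphism of $S^2$, and this preserves over- and undercrossings. Thus the chosen component is always on the same side.
\end{proof}

\subsection{Generic coefficients}
Let $\sz(\D;\K)$ be the homology of $\dtw$ over $\K$. Let $\kh(\D;\K)$ denote the homology of the twisted Khovanov differential
\[
d_{\mathit{Kh}}+\sum_{z\in P} x_zX_{c(z)}
\]
over $\K$, where $c(z)$ is the circle through $z$. Both definitions also make sense for partial resolutions of $\D$. By \cite[Theorem 3.1]{J}, the twisted Khovanov complex depends up to homotopy only on the based link and on the sum of the $x_z$ over each component. These sums are algebraically independent. Hence the graded dimension of $\kh(\D;\K)$ is an invariant of the based oriented link. It vanishes for split links, since every resolution of a split diagram has an unbased circle.

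\begin{lemma}\label{lem:semi}
In each $\delta$-grading, $\dim\sz(\D;\K)$ is at most $\dim\sz(\D)$ and at most $\dim\kh(\D;\K)$.
\end{lemma}

\begin{proof}
The rank of a matrix cannot increase under specialization. Setting $x_z=0$ gives the first bound. For the second, multiply each term $x^SD_{IJ,S}$ by $\varepsilon^{w(J)-w(I)+|S|-1}$. Over $\K(\varepsilon)$, the result is conjugate to $\varepsilon^{-1}\dtw$ with each $x_z$ replaced by $\varepsilon x_z$. It therefore has the same ranks as $\dtw$. At $\varepsilon=0$ it is the twisted Khovanov differential.
\end{proof}

\section{Cubes of Koszul complexes}\label{sec:cubes}

We now show that a few properties characterize $\dtw$. A \emph{Koszul cube} is an $R[[U]]$-linear differential
\[
D=\sum_{j\ge0}\ \sum_{I\le J}U^jD^j_{IJ}\qquad\text{on}\qquad\bigoplus_IK_I[[U]]
\]
which is odd with respect to $\delta$ and has $D^0_{II}=\partial$. Here $U$ has $\delta$-degree zero. The cube is \emph{normal} if every term lowers $\delta$. In that case its \emph{leading term}, the part lowering $\delta$ by one, is itself a differential.

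Given an even map $G:K_I\to K_J$, with $I<J$ or with $I=J$ and $j>0$, we may conjugate $D$ by $1+U^jG$. This adds $[\partial,G]$ to $D^j_{IJ}$. Every other component it affects has a larger power of $U$, or the same power and a larger face. We call a $U$-adically convergent composite of such conjugations a \emph{change of basis}. It preserves the subquotient complex of each face, up to isomorphism.

Write $H^k(I,J)$ for the homology of $\Hom_R(K_I,K_J)$ in the maps lowering $\delta$ by $k$.

\begin{lemma}\label{lem:ext}
Let $I\le J$, let $m=w(J)-w(I)$, and let $g$ be the total genus of the saddle cobordism between the two resolutions. Then $H^k(I,J)=0$ for $k<m-g$. In particular, $H^k(I,J)=0$ for $k<0$. If $I<J$, then $H^1(I,J)=0$ unless the face is an edge or a ladybug.
\end{lemma}

\begin{proof}
Let the cobordism have $\kappa$ components. Its Euler characteristic gives
\[
b_I+b_J+2=m+2\kappa-2g .
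\]
Each component meets both ends, so $g\le m/2$. By \eqref{eq:delta},
\[
H^k(I,J)=\Ext_R^{k-s}(R_I,R_J),\qquad s=\tfrac12(m+b_J-b_I).
\]

An element of $A_I\cap A_J$ is a function on $P$ which is constant on each component of the cobordism and zero on the based one. So this group has rank $\kappa-1$, and $\af_IR_J$ has height $b_I-\kappa+1$ in the Laurent polynomial ring $R_J$. That ring is Cohen--Macaulay, so the $\Ext$ groups vanish in degrees below this height. Now $s+b_I-\kappa+1=m-g$.

Finally, $m\ge1$ and $m-g\le1$ force $m=1$ or $(m,g)=(2,1)$. The latter case is a ladybug.
\end{proof}

\begin{proposition}\label{prop:normal}
Every Koszul cube becomes normal after a change of basis. This can be done without altering the parts of the edge maps $D^0_{IJ}$ which lower $\delta$.
\end{proposition}

\begin{proof}
Induct on $j$, and for fixed $j$ on the dimension of the face. The equation $D^2=0$ expresses $[\partial,D^j_{IJ}]$ as a sum of products of two components already treated. This sum lowers $\delta$ by at least two. Hence the part of $D^j_{IJ}$ which raises $\delta$ is a cycle. By Lemma \ref{lem:ext} it equals $[\partial,G]$ for an even map $G$ raising $\delta$. Conjugate by $1+U^jG$.
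\end{proof}

\begin{proposition}\label{prop:unique}
Let $D$ be a normal Koszul cube, and let $d$ be its leading term at $U=0$. Suppose that:
\begin{enumerate}
\item[(i)] each edge map $d_{IJ}$ has entries in $\F[A_I+A_J]$ and is nonzero modulo $\mf$;
\item[(ii)] for each ladybug, numbered as in Lemma \ref{lem:lady}, the homology of that face of $D$ at $U=0$ is annihilated by $1+\alpha_1\alpha_3$ or by $1+\alpha_1\alpha_3^{-1}$.
\end{enumerate}
Then a change of basis preserving $\delta$ makes $d=\dtw$.
\end{proposition}

\begin{proof}
Induct on the dimension of the face. If $d$ and $\dtw$ agree on all proper faces of $I<J$, then $d_{IJ}+\dtw_{IJ}$ is a cycle. It suffices to show that its class in $H^1(I,J)$ is zero, since we can then conjugate it away. By Lemma \ref{lem:ext}, only two cases arise.

\emph{Edges.} Both complexes and both maps are defined over $R'=\F[A_I+A_J]$. The quotient of $R'$ belonging to the resolution with more circles is $\F$. The quotient belonging to the other is a Laurent polynomial ring $\F[T^{\pm1}]$. Over $R'$, the group $H^1(I,J)$ is therefore
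\[
\Hom_{R'}(\F[T^{\pm1}],\F)=\F\qquad\text{or}\qquad\Ext^1_{R'}(\F,\F[T^{\pm1}])=\F,
\]
for a split or a merge respectively. Neither map is null-homotopic, because both are nonzero modulo $\mf$ while $\partial$ vanishes modulo $\mf$. So the two classes agree.

\emph{Ladybugs.} Here $H^1(I,J)=\Hom_R(R_I,R_I)=R_I$, and the class in question is $\Phi+\Phi_{\mathrm{Sz}}$, where $\Phi$ belongs to $D$. Thus $N=(1+u)(1+v)\Phi$ lies in $R_I$ and satisfies
\begin{equation}\label{eq:N}
N\equiv u+v\pmod{(1+u)(1+v)} .
\end{equation}
In particular, $N$ is not a unit and is prime to $1+u$ and $1+v$.

The cokernel of $\Phi$ is a submodule of the localized homology of the face. By (ii), $N$ divides the prime element $1+\alpha_1\alpha_3^{\pm1}$, so it is a monomial multiple of that element. Setting $u=1$ in \eqref{eq:N} gives $N=1+\alpha_3\alpha_1^{-1}$, which forces the minus sign. Hence $N=\mu(u+v)$ for a monomial $\mu$. By \eqref{eq:N}, $\mu$ becomes $1$ when $u=1$ and also when $v=1$. It is thus a power of $u$ and a power of $v$, so $\mu=1$. Therefore $\Phi=\Phi_{\mathrm{Sz}}$.
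\end{proof}

\section{The link surgery spectral sequence: the leading term}\label{sec:floer}

We now put Bloom's complex into the form just studied. For $\omega\in\{0,1,\infty\}^n$, let $\D(\omega)$ be the partial resolution in which the crossings labeled $\infty$ are left alone, and let $Y_\omega=-\Sigma(\D(\omega))$. Each $\omega$ determines a face of the cube.

\subsection{Local coefficients}
Let $M$ be the branched double cover of the complement of small balls around the crossings. Every $Y_\omega$ is a filling of $M$, and every cobordism in the link surgery construction contains $M\times[0,1]$.

Let $B$ be the part of the complement on the upper side of the projection sphere, in the sense of Lemma \ref{lem:lady}. It has two lifts to $M$. For $z\in P$, let $\gamma_z$ run from $z_0$ to $z$ in the first lift and return in the second.

These loops generate $H_1(M)$. Indeed, for marks on adjacent edges at a crossing, $\gamma_z-\gamma_{z'}$ is homologous to the lift of an arc joining adjacent ends on the boundary of the crossing ball. Such lifts generate $H_1(\partial M)$. Since some resolution has one circle, $M$ is a link exterior in $S^3$, so $H_1(\partial M)$ maps onto $H_1(M)$. Evaluation on the $\gamma_z$ therefore embeds each $H^1(Y_\omega;\Z)$ in $\Z^P$.

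For a vertex $I$, the image is $A_I$. To see this, span each unbased circle $c$ by a disk on the lower side. The disks lift to spheres dual to a basis of $H^1(Y_I)$. The sphere for $c$ meets $\gamma_z$ once if $z\in c$ and misses it otherwise. The signs agree, because along $c$ the sphere locally separates the two lifts of $B$. For a ladybug, the same argument applies to a disk under the lower component, with a sign which is constant on each segment. It gives a class in the cohomology of the corresponding $Y_\omega$ whose monomial maps to $\alpha_1\alpha_3^{\pm1}$ in $R_I$.

The cobordism across the whole cube is spin. Indeed, its branch surface in $S^3\times[0,1]$ is the transverse zero set of a complex function $f$, whose real part defines the black regions and whose imaginary part is the height. The cover $\{\zeta^2=f\}\subset S^3\times[0,1]\times\mathbb C$ is then stably parallelizable. Fix a spin structure on it and restrict to $M$.

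A spin$^c$ connection now determines a $U(1)$ connection over $M$. Its holonomies around the $\gamma_z$ give a map from each configuration space to $(\mathbb R/\Z)^P$. Pulling back the universal cover gives a local system $\Gamma$ of free rank one $R$-modules. A trajectory on a cobordism receives a weight $T^\nu$, $\nu\in\Z^P$, from its restriction to the cylinders $\gamma_z\times\mathbb R$. Thus the system is supported in the product region.

\subsection{The complex over $R[[U]]$}
We recall the form of the construction in \cite[\S\S4--8]{Bl}. The link surgery complex $X$ is the sum of the ``to'' complexes $\check C(Y_I)$, with a differential indexed by the faces. Bloom's complex for $\hmt$ is the cone of a filtered chain map $U_\dagger:X\to X'$, where $X'$ is a second copy of $X$. To define this map, he removes a ball and prescribes a boundary-unstable critical point on the new $S^3$ end.

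His chain identities use only that there are no isolated trajectories out of this critical point. They therefore hold also for the boundary-unstable critical point which represents the ball itself. This gives a second filtered chain map $\varphi:X\to X'$, which induces the continuation isomorphism at each vertex. Use coefficients in $\Gamma$ throughout, and put
\[
\mathcal X=\operatorname{Cone}\bigl(U_\dagger+U\varphi:\ X[[U]]\to X'[[U]]\bigr).
\]
Setting $U=0$ and $T_z=1$ recovers Bloom's complex. Subscripts $\omega$ will denote the subquotients belonging to a face.

\begin{proposition}\label{prop:surgery}
The following hold with coefficients in $\Gamma$ or in $\Gamma_\K=\Gamma\otimes_R\K$.
\begin{enumerate}
\item[(a)] The complex $X'_\omega$ has homology $\hmto(Y_\omega)$. The complex $\mathcal X_\omega$ is quasi-isomorphic, compatibly, to the cone of $U_\dagger+U\varphi$ for the single manifold $Y_\omega$. At $U=0$ its homology is $\hmt(Y_\omega)$.
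\item[(b)] Let $\omega'$ be obtained from $\omega$ by changing some entries from $\infty$ to $0$. For suitable identifications in \textup{(a)}, the projection $X'_\omega\to X'_{\omega'}$ induces the map of the $2$-handle cobordism $Y_\omega\to Y_{\omega'}$, up to a unit of $\F[[U_\dagger]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We follow \cite[\S\S6--8]{Bl}. The identities obtained by counting ends hold with local coefficients, because weights multiply under concatenation. Two further inputs come from the exact triangle: the cancellation in pairs over $\overline{\mathbb{CP}}{}^2$, and the calculation of the map $\check L$. Both hold for local systems supported in the product region, by \cite[Theorem 5.12 and its proof]{KMOS}.

Consequently, Bloom's maps which remove one coordinate of the cube at a time are quasi-isomorphisms. Their chain identities are linear in the critical point prescribed on $S^3$, so they also define chain maps for $U_\dagger+U\varphi$. These are quasi-isomorphisms modulo $U$, hence over power series. This proves (a).

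For (b), remove the coordinates in question last. For one coordinate, the pentagon identity of \cite[\S6]{Bl} says that the composite
\[
\operatorname{Cone}\bigl(\check C(Y_0)\to\check C(Y_1)\bigr)\longrightarrow\check C(Y_\infty)\longrightarrow\check C(Y_0)
\]
is homotopic to the projection followed by $\check L$. On homology, $\check L$ is multiplication by the unit $\sum_{k\ge0}U_\dagger^{k(k+1)/2}$. Now iterate.
\end{proof}

The variable $U$ records the module structure, in the following sense. Suppose that $H=\hmto(Y_\omega;\Gamma_\K)$ is the sum of towers and a finite-dimensional module. On power series with coefficients in a tower, $U_\dagger+U$ is surjective with torsion-free kernel. On power series with coefficients in a finite-dimensional summand, it is injective, and its cokernel is that summand with $U$ acting as $U_\dagger$. Thus, over $\K[[U]]$,
\begin{equation}\label{eq:tors}
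\operatorname{Tors}H_*(\mathcal X_\omega)\cong H/(\text{towers})=\hmred(Y_\omega;\Gamma_\K).
\end{equation}
This is natural for the projections in (b). If there are no towers, all the homology is torsion.

\begin{theorem}\label{thm:model}
The complex $\mathcal X$ is homotopy equivalent, compatibly with all faces, to a normal Koszul cube whose leading term at $U=0$ is $\dtw$.
\end{theorem}

\begin{proof}
Suppose that $Y_\omega$ is a connected sum of copies of $S^1\times S^2$. With a metric of positive scalar curvature there are only reducible critical points, all in the torsion spin$^c$ structure \cite[\S36.1]{KM}. Filtering by Morse index on the torus $\mathbb T$ of flat connections gives a spectral sequence from $H_*(\mathbb T;\Gamma)\otimes\F[U_\dagger^{-1}]$ to $\hmto(Y_\omega;\Gamma)$. Since $H^1(Y_\omega)$ embeds in $\Z^P$, the group $H_*(\mathbb T;\Gamma)$ is concentrated in degree zero. So the spectral sequence collapses, and
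\begin{equation}\label{eq:vertex}
\hmt(Y_\omega;\Gamma)=\F[\Z^P/H^1(Y_\omega)],
\end{equation}
supported in a single degree. At a vertex this is $R_I$.

In the torsion spin$^c$ structure on $Y_I$, connections are $1$-forms modulo gauge. Choose a representative form for each critical point, and trivialize $\Gamma$ by its integrals over the $\gamma_z$. All weights at this vertex then lie in $A_I$. The corresponding summand of $\mathcal X_I/U$ is thus extended from a bounded-below free complex over $\F[A_I]$, with homology $\F$ in one degree. It is homotopy equivalent to $K_I$ by maps defined over $\F[A_I]$. The other spin$^c$ summands are acyclic free complexes over a regular ring, hence contractible.

Transfer the differential of $\mathcal X$ along these equivalences by the homological perturbation lemma. The series converges, since each correction advances in the cube or raises the power of $U$. By \cite[\S9]{Bl}, the edge maps modulo $(\mf,U)$ are nonzero and lower $\delta$ by one, and Bloom's mod 2 grading agrees with $\delta$ up to a constant. We have therefore obtained a Koszul cube. Make it normal by Proposition \ref{prop:normal}.

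It remains to check the hypotheses of Proposition \ref{prop:unique}. An edge cobordism, read from its end with smaller $b_1$, is a $2$-handle attached to a $0$-framed unknot. Its $H^2$ injects into that of the other end. So only its spin structure connects the torsion spin$^c$ structures. A trajectory in this structure is given by a $1$-form whose limits differ from our representatives by gauge transformations. Its weight therefore lies in $A_I+A_J$, which gives (i).

For a ladybug, $\D(\omega)$ is an unlink. By Proposition \ref{prop:surgery}(a), the homology of the face at $U=0$ is \eqref{eq:vertex}. This module is annihilated by $\af_I$, since the circles meeting no arc give classes in $H^1(Y_\omega)$, as does the union of the two components when it is unbased. It is also annihilated by $1+T^\xi$, where $\xi$ is the class of the disk under the lower component. We saw that $T^\xi$ maps to $\alpha_1\alpha_3^{\pm1}$, so (ii) holds.
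\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $U=0$ and $T_z=1$ in Theorem \ref{thm:model}. The vertex differentials vanish, and the leading term is $d_{\mathrm{Sz}}$. The edge maps lower $\delta$ by exactly one, since modulo $\mf$ they are unaffected by changes of basis. So the other terms raise $t$ by at least two. Filtering by $\delta$ gives the spectral sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
Compute Bloom's spectral sequence by canceling the terms which raise $t$ by $1,2,\dots$ in turn. Suppose that the terms canceled at a given stage lower $\delta$ by exactly one. The cancellation formula shows that the new differential again lowers $\delta$ by odd amounts. Its leading term is the result of the same cancellation in Szab\'o's complex. The first claim follows by induction. The other two hold because a term lowering $\delta$ by three or more needs a range of at least four gradings.
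\end{proof}

\section{The spectral sequence for a family of torus knots}\label{sec:torus}

We now prove Theorem \ref{thm:torus}. Let $\Delta_p^2$ be the full twist on $p$ strands, and let $e_i$ be the cup-cap resolution of $\sigma_i$. For $\sigma_i^{-1}$, the $0$-resolution is $e_i$ and the $1$-resolution is the identity. For odd $p$, take $\D$ to be the closure of
\[
\Delta_p^{-4}\,\sigma_1^{-1}\sigma_2^{-1}\cdots\sigma_{p-1}^{-1}.
\]
This is a diagram of $K_p$, and $Y_p=-\Sigma(K_p)$ is the Brieskorn sphere $\Sigma(2,p,2p+1)$. We call the displayed $p-1$ crossings the \emph{last crossings}.

\subsection{A vanishing range}
For a diagram with $n$ crossings, it is convenient to replace $\delta$ by
\begin{equation}\label{eq:lambda}
\lambda=\tfrac14\operatorname{writhe}-\delta=\tfrac12\bigl(b_I+w(I)\bigr)-h-\tfrac14n .
\end{equation}
This does not depend on the orientation, and differentials raise it. Let $\lambda_{\min}(\D)$ be the least degree of $\kh(\D;\K)$, or $\infty$ if the group is zero. It is invariant under regular isotopy, and a positive kink adds $\frac14$. For the two resolutions of a crossing, the skein sequence gives
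\begin{equation}\label{eq:skein}
\lambda_{\min}(\D)\ge\min\bigl\{\lambda_{\min}(\D_0)-\tfrac14,\ \lambda_{\min}(\D_1)+\tfrac14\bigr\}.
\end{equation}
Let $Z_r$ be the closure of $\Delta_r^{-4}$. The next proof is a skein induction of the kind used by Sto\v si\'c \cite{Sto}, shortened by the vanishing for split links.

\begin{lemma}\label{lem:vanish}
For odd $r$ and any basepoint, $\lambda_{\min}(Z_r)\ge(r-1)/2$. Moreover, $\kh(Z_3;\K)$ is supported in $\lambda\le2$.
\end{lemma}

\begin{proof}
Put $J_{j+1}=\sigma_j\cdots\sigma_1\sigma_1\cdots\sigma_j$. Let $L(j,m)$ be the closure of $J_{j+1}^{-2}\cdots J_{j+m}^{-2}$ on $j+m$ strands, so that $Z_r=L(1,r-1)$. We claim that, for $j\ge1$ and $j+m$ odd,
\begin{equation}\label{eq:claim}
\lambda_{\min}\bigl(L(j,m)\bigr)\ge\tfrac12\bigl(m-(j-1)^2\bigr).
\end{equation}
For $m=0$, the link is split or is the crossingless unknot, and the claim is clear.

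For $m>0$, resolve the $4j$ crossings of $J_{j+1}^{-2}$. The closure of the resolved tangle in an annulus has $j'$ essential circles, with $j'\equiv j+1\pmod2$, and possibly some trivial circles. The outer strands encircle this annulus. So the resulting link is regularly isotopic to the split union of $L(j',m-1)$ and the trivial circles. Since $j'+m-1$ is odd, the first part is nonempty. We may therefore ignore resolutions with a trivial circle, and in the others $j'\geq1$.

The identity resolution has $j'=j+1$. In \eqref{eq:skein} it is shifted by $j$, and
\[
j+\tfrac12(m-1-j^2)=\tfrac12\bigl(m-(j-1)^2\bigr).
\]
Any other resolution has $1\le j'\le j-1$, so $j\ge2$. The cyclic word $J_{j+1}^{-2}$ contains four disjoint pairs of equal adjacent letters. Giving both letters of a pair the $0$-resolution creates a trivial circle. Hence at least four crossings have the $1$-resolution, and the shift is at least $\frac14(4-(4j-4))=2-j$. Since
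\[
2-j+\tfrac12\bigl(m-1-(j-2)^2\bigr)=\tfrac12\bigl(m-(j-1)^2\bigr),
\]
the claim follows by induction on $m$.

For the last statement, only resolutions with one circle contribute over $\K$. Such a resolution of $Z_3$ has at least two cup-caps among its twelve crossings. So $w(I)\le10$, and $\lambda\le2$ by \eqref{eq:lambda}.
\end{proof}

Define the \emph{level} in the complex of $\D$ to be $\lambda-(p-1)/4$. Resolving only the last crossings divides the cube into faces indexed by $\eta\in\{0,1\}^{p-1}$, which we call \emph{pieces}.

\begin{lemma}\label{lem:pieces}
The link of a piece $\eta$ is either split or isotopic to $Z_r$, where $r=w(\eta)+1$ is odd. In the second case, the isomorphism of twisted Khovanov homologies takes level to the grading $\lambda$ of $Z_r$.
\end{lemma}

\begin{proof}
The link is obtained by closing the resolved tangle in an annulus and giving the annulus two negative full twists. A maximal run $e_ie_{i+1}\cdots e_{i+k-1}$ closes up to one circle, which is trivial for odd $k$ and essential for even $k$. If there is an odd run, the link is split. Otherwise there are $p-r$ cup-caps and $r$ essential circles, so the link is $Z_r$.

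Two negative twists of an annulus with $k$ strands give $\Delta_k^{-4}$ together with $2k$ negative kinks. The writhe of the piece thus exceeds that of $Z_r$ by $2(p-r)$. Its position in the cube shifts $\lambda$ by a further $\frac14((r-1)-(p-r))$. The total shift is $(p-1)/4$.
\end{proof}

\subsection{The cobordism maps}
Grade the ``from'' groups so that the generator of $\hmfrom(S^3)$ has degree zero, and put $g=(p-1)/2$. Rustamov's calculation \cite{Ru}, transferred to monopoles by \cite{KLT} or \cite[Theorem 1.4]{Dai} and dualized, gives
\begin{equation}\label{eq:HM}
\hmfrom(Y_p)\cong\F[[U]]_{0}\ \oplus\ \bigl(\F[U]/U^{\lceil g/2\rceil}\bigr)_{0}\ \oplus\ \bigoplus_{i=1}^{g-1}\bigl(\F[U]/U^{\lceil(g-i)/2\rceil}\bigr)^{\oplus2}_{-i(i+1)} .
\end{equation}
The subscripts are the degrees of the generators, and the torsion submodule is $\hmred(Y_p)$. It follows that $\dim\hmt(Y_p)=2p-3$ for $p\ge3$.

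Let $\jmath$ be the conjugation involution. It acts by reflecting the graded root \cite[Lemma 2.5 and its proof]{Dai}. In particular, it exchanges the two non-torsion elements of degree zero in $\hmfrom(Y_3)$.

For odd $r<p$, giving $\sigma_r^{-1},\dots,\sigma_{p-1}^{-1}$ the $0$-resolution turns $\D$ into a diagram of $K_r$. Let $W:Y_p\to Y_r$ be the corresponding cobordism, where $Y_1=S^3$. Let $F$ denote the map induced by projection onto this face, with coefficients in $\Gamma_\K$.

\begin{lemma}\label{lem:F}
The map $F:\hmto(Y_p;\Gamma_\K)\to\hmto(Y_r;\Gamma_\K)$ restricts to an isomorphism of towers. If $p\ge7$ and $r=3$, then the induced map on reduced groups is nonzero and vanishes on $\ker U$.
\end{lemma}

\begin{proof}
Resolve the crossings one at a time, starting with $\sigma_{p-1}^{-1}$. Without the factor $\Delta_p^{-4}$, each $0$-resolution would be an unknot and each $1$-resolution a two-component unlink. Inserting this factor performs $\pm1$ surgery on the preimage of the braid axis. That preimage is a null-homologous knot, since $p$ is odd, so $H_1$ is unchanged.

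In each surgery triangle, then, the first two manifolds are homology spheres and the third has $b_1=1$. The framing producing the third exceeds that producing the second by one. Hence each handle has framing $-1$, and $W$ has the diagonal negative definite form of rank $p-r$.

The local system is trivial on a homology sphere. By Proposition \ref{prop:surgery}(b), up to a unit,
\[
F=\sum_{\s}T^{\nu(\s)}F_\s ,
\]
where $F_\s$ is the untwisted map for the spin$^c$ structure $\s$. The vector $\nu(\s)-\nu(\s')$ lists the pairings of $\s-\s'$ with the cylinders $\gamma_z\times[0,1]$. These cylinders generate $H_2(W,\partial W)$, because the $\gamma_z$ generate the meridians of the attaching circles. So the monomials $T^{\nu(\s)}$ are distinct.

Each $F_\s$ has degree $(c_1(\s)^2+p-r)/4\le0$, and is an isomorphism on $\overline{\mathit{HM}}$ because $W$ is negative definite with $b_1=0$ \cite[\S39.1]{KM}. Some $F_\s$ have degree zero, and the sum of their monomials is nonzero in $\K$. The towers of $Y_p$ and $Y_r$ begin in the same degree, so the first claim follows.

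Now let $p\ge7$ and $r=3$. Then $\lceil g/2\rceil\ge2$, so by \eqref{eq:HM} the kernel of $U$ lies in negative degrees. The group $\hmred(Y_3)=\F$ lies in degree zero. Hence every $F_\s$ vanishes on $\ker U$.

To see that $F$ is nonzero, let $\tau$ be the covering involution of $W$. It acts by $-1$ on $H^2(W)$, since the quotient is $S^3\times[0,1]$. Thus $\tau^*\s=\bar\s$. On each end, $\tau$ belongs to the Seifert circle action and is isotopic to the identity. It follows that $F_\s=F_{\bar\s}$, and so $F_\s$ commutes with $\jmath$.

Choose a non-torsion element $e\in\hmfrom(Y_p)$ of degree zero. Then $e+\jmath e$ is torsion. If $F_\s$ has degree zero, then $F_\s(e)$ is non-torsion of degree zero, and
\[
F_\s(e+\jmath e)=(1+\jmath)F_\s(e)\ne0 .
\]
As the monomials are distinct, $F(e+\jmath e)\ne0$.
\end{proof}

\begin{lemma}\label{lem:Z3}
Over $\K[[U]]$, every piece whose link is $Z_3$ has homology $\K[[U]]/U$.
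\end{lemma}

\begin{proof}
By \eqref{eq:tors}, it suffices to show that $\hmto(-\Sigma(Z_3);\Gamma_\K)$ has dimension one. On each spin$^c$ component, the local system is determined by the embedding $H^1(-\Sigma(Z_3))\to\Z^P$. It is therefore obtained by field extension from the system over the fraction field of $\F[H^1]$. So the dimension does not depend on the diagram, and we may take $p=3$.

The pieces $01$ and $10$ are then split diagrams, and they are acyclic over $\K$. The piece $11$ is $Z_3$, and the quotient piece $00$ is an unknot. By Lemma \ref{lem:F}, the projection $\hmto(Y_3;\Gamma_\K)\to\hmto(S^3;\Gamma_\K)$ is an isomorphism on towers. It is thus surjective with one-dimensional kernel, and this kernel is the homology of the piece $11$.
\end{proof}

\subsection{Failure of collapse}
Fix an odd $p\ge7$. Let $C$ be the normal Koszul cube of Theorem \ref{thm:model}, with scalars extended to $\Lambda=\K[[U]]$. Its differential raises level by positive odd amounts. The pieces with $w(\eta)\ge3$ form a subcomplex. Let $Q$ be the quotient by this subcomplex. The projection $F$ to the face of $K_3$ factors through $Q$.

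We simplify these complexes by canceling unit entries of the leading term until that term is divisible by $U$. By the cancellation formula, the homotopy equivalences involved do not decrease level, and the new differential still raises level by positive odd amounts. The generators that remain form a basis for twisted Szab\'o homology. Let $\bar C$ and $\bar Q$ be the results, with superscripts denoting level, and let $\pi:\bar C\to\bar Q$ be the induced chain map.

By Lemmas \ref{lem:semi}, \ref{lem:vanish} and \ref{lem:pieces}, the twisted Szab\'o homology of a piece vanishes if its link is split, and lies in levels at least $(r-1)/2$ if its link is $Z_r$. We draw two conclusions.

First, $\bar C$ has no negative levels, and the subcomplex $w(\eta)\ge3$ has no twisted Szab\'o homology below level two. By the long exact sequence,
\begin{equation}\label{eq:inj}
\pi_0:\bar C^1\to\bar Q^1\quad\text{is injective modulo }U,
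\end{equation}
where $\pi_0$ is the level-preserving part of $\pi$.

Second, we can describe $\bar Q$ by simplifying its pieces separately. The unknot piece gives $\Lambda$ in level zero. A piece $Z_3$ gives a complex in levels one and two whose differential is divisible by $U$. By Lemma \ref{lem:Z3}, this complex is $\Lambda\xrightarrow{U}\Lambda$. There are no maps between different pieces of this kind, since they all have $w(\eta)=2$. The map out of level zero vanishes, because the map following it is injective. Thus
\begin{equation}\label{eq:Q}
\bar Q=\bar Q^0\oplus\bigl(\bar Q^1\xrightarrow{\ U\iota\ }\bar Q^2\bigr),\qquad\iota\text{ an isomorphism.}
\end{equation}

\begin{proposition}\label{prop:strict}
For odd $p\ge7$, we have $\dim_\K\sz(\D;\K)>\dim\hmt(Y_p)$.
\end{proposition}

\begin{proof}
The complex $\bar C/U$ has dimension $\dim_\K\sz(\D;\K)$, and its homology is $\hmt(Y_p)\otimes\K$. If the proposition fails, the entire differential $\bar D$ of $\bar C$ is therefore divisible by $U$. Assume that it is.

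Write the component of $\bar D$ from level one to level two as $Ud$. Since $\pi$ is a chain map which does not decrease level, \eqref{eq:Q} gives $\pi_0d=\iota\pi_0$ on $\bar C^1$. By \eqref{eq:inj}, the map $d$ is injective modulo $U$.

By Lemma \ref{lem:F} and \eqref{eq:tors}, there is a cycle $y\in\bar C$ whose class is torsion and satisfies $F[y]\ne0$. We may take $y$ to be homogeneous modulo 2. The class $\pi[y]$ is then nonzero and torsion, so $y$ has even level by \eqref{eq:Q}. Write
\[
U^ky=\bar D\xi,\qquad\xi=\xi_1+\xi_3+\cdots,\qquad y=y_0+y_2+\cdots,
\]
with $k\ge1$ and subscripts denoting level. Comparing levels gives $y_0=0$ and $U^{k-1}y_2=d\xi_1$. Since $d$ is injective modulo $U$, we have $\xi_1=U^{k-1}\theta$ for some $\theta\in\bar C^1$, and $d\theta=y_2$.

By our assumption, $y'=U^{-1}\bar D\theta$ is an element of $\bar C$. It is a cycle, and $U[y']=0$. The difference $y-y'$ lies in levels at least four, so $\pi(y)=\pi(y')$ by \eqref{eq:Q}. Hence
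\[
F[y]=F[y']=0,
\]
because $F$ vanishes on $\ker U$. This contradicts the choice of $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
We computed $\dim\hmt(Y_p)=2p-3$ from \eqref{eq:HM}. The dimension of a complex and that of its homology have the same parity. Proposition \ref{prop:strict} and Lemma \ref{lem:semi} therefore give
\[
\dim\sz(K_p)\ge\dim_\K\sz(\D;\K)\ge2p-1 .
\]

For the last claim, cancel the acyclic Koszul complexes in the twisted Szab\'o complex of a diagram over $\K$. One generator remains for each resolution with a single circle. By \eqref{eq:delta}, the differential joins only vertices $I<J$ with $w(J)-w(I)=2$. Such a square is a ladybug, and its coefficient is given by Lemma \ref{lem:lady}.

Now form a connected sum of two diagrams at their basepoints. The two arcs of a ladybug lie in the same summand, as do the unbased circles at its intermediate vertices. So the simplified complex of the sum is the tensor product of those of the summands, after field extension. The dimension of $\hf$ is also multiplicative under connected sum. For the connected sum of $m$ copies of $K_7$, the ratio in the theorem is therefore at least $(13/11)^m$.
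\end{proof}

\end{document}
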